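\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{notation}[subsubsection]{Notation}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{question}[subsubsection]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\CHur}{CHur}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Surj}{Surj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}
\newcommand{\ZZ}{\mathbb Z}
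\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\bn}{\mathbf n}
\newcommand{\cj}[2]{{}^{#1}#2}

\title{The optimal slope of homological stability for Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finite rack, we prove that the $i$th integral homology group of the connected Hurwitz space is stable under adding branch points from a component $c_\lambda$ as soon as there are more than $3i+3|c_\lambda|$ of them. The coefficient $3$ is the best possible. We also bound the Betti numbers of these spaces. It follows that the $H$-moment of class groups of imaginary quadratic extensions of $\FF_q(t)$ has its predicted value once $q>46|H|^2$, and that for large $q$ the count of covers with inertia in one conjugacy class has error exponent at most $5/6+\varepsilon$, whatever the group.
\end{abstract}

\maketitle
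\tableofcontents

\section{Introduction}

Landesman and Levy \cite{LL} proved that the homology of the connected Hurwitz spaces of a finite rack $c$ is stable in a range $n>Ii+J$, where $n$ counts branch points and $i$ is the homological degree. Their proof gives constants $I$ and $J$ that are exponential in the size of the rack, and they ask for better ones \cite[\S11.4]{LL}. We show that one can take $I=3$ and $J=3|c|$ for every rack, and that no smaller $I$ works for the transpositions in $S_3$. The constant $I$ controls the error terms in the arithmetic applications of Hurwitz spaces and, together with the Betti numbers, it controls how large the finite field has to be. We describe two such consequences first, and then state the topological theorems.

\subsection{Application 1: Cohen--Lenstra moments}

For $q$ an odd prime power and $n\geq 3$ odd, let $\mathfrak S_n$ be the set of quadratic extensions $K=\FF_q(t)(\sqrt f)$ with $f\in\FF_q[t]$ squarefree of degree $n$. Write $\mathcal O_K$ for the integral closure of $\FF_q[t]$ in $K$.

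\begin{theorem}\label{thm:cl}
Let $H$ be a finite abelian group of odd order, and let $q>46|H|^2$ be a prime power coprime to $2|H|$. Put $\theta=27|H|/(4\sqrt q)$, so that $\theta<1$. As $n\to\infty$ through odd integers,
\[
\frac1{|\mathfrak S_n|}\sum_{K\in\mathfrak S_n}|\Surj(\Cl(\mathcal O_K),H)|
=\bigl|(\wedge^2H)[q-1]\bigr|+O_{H,q}\bigl(n^{|H|}\theta^{n/3}\bigr).
\]
\end{theorem}

The proof is in \S\ref{proof:cl}.

\begin{remark}
Building on \cite{EVW}, Landesman and Levy \cite{LLcl} computed these moments for $q$ sufficiently large in terms of $H$. For large $q$, Ma \cite{Ma} obtained the error term $O((q^n)^{-1/(4r+6)+\varepsilon})$, where $r$ is the rank of $H$. Theorem~\ref{thm:cl} gives the exponent $-1/6+\varepsilon$ in every rank. For certain small groups, such as $\ZZ/7\ZZ$, Ma's machine computations give a better exponent than ours.
\end{remark}

\subsection{Application 2: Counting covers of the line}

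Let $G$ be a finite group generated by a union $c=c_1\cup\dots\cup c_\upsilon$ of nontrivial conjugacy classes. Let $q$ be a prime power coprime to $|G|$ such that $c$ is closed under $q$th powers. We write $\CHur^{G,c}_{n,\FF_q}$ for the Hurwitz scheme of geometrically connected $G$-covers of $\mathbb A^1$, pointed over $\infty$, with $n$ branch points and inertia in $c$; see \cite[Definition 2.3.1]{LL}.

\begin{theorem}\label{thm:points}
Suppose $q>46|c|^2$, and put $\theta=27|c|/(4\sqrt q)<1$. Let $Z$ be a geometrically irreducible component of $\CHur^{G,c}_{n,\FF_q}$, or of its quotient scheme by $G$, whose covers have $n_\lambda\geq1$ branch points of class $c_\lambda$ for each $\lambda$. Let $Y$ be the $\FF_q$-form of the colored configuration space $\Conf_{n_1,\dots,n_\upsilon}$ that parameterizes branch loci colored by inertia class. With $\nu=\min_\lambda n_\lambda$, we have
\[
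|Z(\FF_q)|=|Y(\FF_q)|+O_{|c|,q}\bigl(\nu^{|c|}\theta^{\nu/3}q^n\bigr).
\]
In particular, if $c$ is a single conjugacy class, then
\[
|Z(\FF_q)|=q^n-q^{n-1}+O_{|c|,q}\bigl(n^{|c|}(27|c|/4)^{n/3}q^{5n/6}\bigr).
\]
\end{theorem}

The proof is in \S\ref{proof:points}.

\begin{remark}
For simply branched covers of any degree $d$ and large $q$, this gives the error exponent $5/6+\varepsilon$. The exponents obtained in \cite{Ma} for $d=5,6,7$ are $0.886$, $0.917$ and $0.947$. The number $5/6$ is familiar as the exponent of the secondary term in the count of cubic fields.
\end{remark}

\subsection{Homological stability results}

Let $c$ be a finite rack with components $c_1,\dots,c_\upsilon$, for example a generating union of $\upsilon$ conjugacy classes in a finite group. For $\bn=(n_1,\dots,n_\upsilon)$, let $\CHur^c_\bn$ be the connected Hurwitz space over $\mathbb C$ with $n_\lambda$ points labeled in $c_\lambda$. For $x\in c_\lambda$, adding a point labeled $x$ gives a map $[x]\colon\CHur^c_\bn\to\CHur^c_{\bn+\mathbf e_\lambda}$, where $\mathbf e_\lambda$ is the $\lambda$th unit vector. Let $\ell(c_\lambda)\leq|c_\lambda|$ be the largest number of terms in a strictly increasing chain of nonempty subracks of $c_\lambda$. The definitions are recalled in \S\ref{sec:racks}. Our main result is the following.

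\begin{theorem}\label{thm:main}
Let $c$ be a finite rack, $c_\lambda$ a component, and $x\in c_\lambda$. The map
\[
[x]\colon H_i(\CHur^c_\bn;\ZZ)\longrightarrow H_i(\CHur^c_{\bn+\mathbf e_\lambda};\ZZ)
\]
is an isomorphism whenever
\[
n_\lambda>3i+|c_\lambda|+2\ell(c_\lambda).
\]
In particular, it is an isomorphism whenever $n_\lambda>3i+3|c_\lambda|$.
\end{theorem}

The computation of the dominant stable homology in \cite{LL} therefore holds in the same range. Below, $G^0_c$ is the reduced structure group of $c$.

\begin{corollary}\label{cor:value}
Suppose $n_\lambda>3i+|c_\lambda|+2\ell(c_\lambda)$ for all $\lambda$. For every component $Z$ of $\CHur^c_\bn$, the projection $Z\to\Conf_\bn$ induces an isomorphism on $H_i(-;\ZZ[1/|G^0_c|])$.
\end{corollary}

Both statements are proved in \S\ref{proof:main}. The next result, proved in \S\ref{proof:sharp}, says that the coefficient $3$ cannot be lowered, even rationally.

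\begin{theorem}\label{thm:sharp}
Let $c$ be a finite rack with one component that surjects onto the rack of transpositions in $S_3$, and let $x\in c$. There are no real numbers $I<3$ and $J$ such that $[x]\colon H_i(\CHur^c_n;\QQ)\to H_i(\CHur^c_{n+1};\QQ)$ is an isomorphism whenever $n>Ii+J$.
\end{theorem}

This applies to the transpositions in $S_3$ and in $S_4$, and to the involutions in the generalized dihedral group $H\rtimes\ZZ/2\ZZ$ when $|H|$ is odd and divisible by $3$.

The quadratic lower bound on $q$ in our applications needs one more estimate, proved in \S\ref{proof:betti}.

\begin{theorem}\label{thm:betti}
Let $c$ be a rack with $m\geq1$ elements and let $k$ be a field. For all $\bn$ and $i\geq0$,
\[
\dim H_i(\CHur^c_\bn;k)\leq\bigl(27m(i+1)\bigr)^m\,(27m/4)^i .
\]
\end{theorem}

\begin{remark}[Comparison with earlier ranges]
Linear ranges were first proved for non-splitting conjugacy classes in \cite{EVW} (see also \cite{RW}), and for all finite racks in \cite{LL}. The closest work to ours is that of Ma \cite{Ma}, who works rationally and calls $1/I$ the slope. Ma shows that, for a given rack, finite computations approximate the optimal slope, and deduces slopes in families from the stabilization of $H_0$. For $H\rtimes\ZZ/2\ZZ$ with $H$ of rank $r$, this gives $I=2r+3$. For the transpositions in $S_3$, Ma reaches $I=29/9$ by computer and records $I=3$ as the expected value. Theorems~\ref{thm:main} and~\ref{thm:sharp} confirm this value, and show that no rack requires a larger one.

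We do not determine the best intercept $J$; see \S\ref{sec:questions}. In particular, for the transpositions in $S_d$ and rational homology in degrees at most $2$, the bounds of Wen \cite{Wen} are better than ours. They are linear in $d$, and are used there to prove the Picard rank conjecture.
\end{remark}

\subsection{Proof ideas}

\subsubsection{The stability range}
Suppose that $c$ has one component. Following Ellenberg--Tran--Westerland \cite{ETW}, we compute the homology of Hurwitz spaces with the cobar complex of the free algebra $T$ on $c$, equipped with a braided coproduct. For every \emph{subset} $U\subset c$, the free algebra $T_U$ on $U$ is a $T$-comodule, and we use it as coefficients. One may picture the resulting complex as parameterizing covers together with a system of arcs from the boundary to branch points, each arc having monodromy in $U$. For $U=c$ it is a version of the Koszul complex of \cite{EVW}, and is highly acyclic. For $U=\emptyset$ it computes the homology we want.

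We pass from one extreme to the other by deleting one element of $U$ at a time, much as in a bad simplex argument for arc complexes \cite{HW}. Comparing $T_U$ with $T_{U\cup\{x\}}$ shows that stabilization by any $x\notin U$ is surjective in a range. On the other hand, stabilization by an element of $U$ is zero. If $c\setminus U$ is not a subrack, choose $x,y\notin U$ with $xyx^{-1}\in U$. The relation $x\cdot y=(xyx^{-1})\cdot x$ then exhibits a composite of two surjections as the zero map. The comparison costs two branch points per homological degree and the second surjection costs one more, which is the source of the coefficient $3$. If $c\setminus U$ is a subrack, we instead apply the theorem inductively to that subrack, with different coefficients.

The induction on homological degree goes back to \cite{EVW,RW}. A descending induction over subsets of $c$, split according to whether the complement is a subrack, is used in \cite[\S5]{LL} to prove that certain localizations vanish. The new point here is that the comodules $T_U$ allow such an induction to be run with no loss in slope. We use the stability theorem of \cite{LL} as an input, but none of its constants.

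\subsubsection{Betti numbers and sharpness}
The same chain of comodules bounds the $i$th Betti number by a count of cells in which the labels contribute a factor $|c|^i$, rather than $|c|^n$, up to a polynomial in $n$. For sharpness, we construct a comodule whose homology is periodic under $(i,n)\mapsto(i+1,n+3)$. The period comes from the relation $xyx=yxy$ in $S_3$.

\subsection{Outline}
Section~\ref{sec:background} fixes notation and recalls the results we quote. Section~\ref{sec:algebra} constructs the stabilization operators and two decompositions of free algebras. The main theorem is proved in Section~\ref{sec:stability} and its sharpness in Section~\ref{sec:sharp}. Section~\ref{sec:betti} bounds Betti numbers, Section~\ref{sec:arith} contains the applications, and Section~\ref{sec:questions} lists what remains open.

\section{Background and notation}\label{sec:background}

Throughout, $k$ is $\ZZ$ or a field, and tensor products are over $k$.

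\subsection{Racks and Hurwitz spaces}\label{sec:racks}

A \emph{rack} is a set $c$ with a binary operation $\triangleright$ such that each map $x\triangleright(-)$ is an automorphism of $(c,\triangleright)$. All our racks are finite. We write $y\mapsto\cj xy$ for the \emph{inverse} of $x\triangleright(-)$. In a group, $x\triangleright y=x^{-1}yx$ and $\cj xy=xyx^{-1}$. These automorphisms generate the \emph{reduced structure group} $G^0_c$, whose orbits are the \emph{components} of $c$.

A subset $E\subset c$, possibly empty, is a \emph{subrack} if $\cj xy\in E$ for all $x,y\in E$. By finiteness, each $x\in E$ then permutes both $E$ and its complement. For any subset $E\subset c$, we let $\ell(E)$ be the largest $r$ for which there are subracks $\emptyset=E_0\subsetneq\dots\subsetneq E_r\subset E$.

The braid group $B_N$ acts on $c^N$, with the generator $\sigma_a$ replacing the entries $(x,y)$ in positions $a,a+1$ by $(y,y\triangleright x)$. Thus $\sigma_a^{-1}$ replaces them by $(\cj xy,x)$. The corresponding cover of the configuration space $\Conf_N$ of $\mathbb C$ is $\Hur^c_N$. The subspace $\CHur^c_\bn$ corresponds to the tuples that generate $c$ as a rack and have $n_\lambda$ entries in $c_\lambda$. If all $n_\lambda\geq1$ and $c$ is the trivial rack on $\upsilon$ elements, this is the colored configuration space $\Conf_\bn$.

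\begin{remark}
In \cite[\S2.2]{LL} the tuples are instead required to generate $G^0_c$. The two conditions agree when all $n_\lambda\geq1$. Otherwise our space is empty, and the space of \cite{LL} is either empty or equal to ours for the union of the components that occur. So the stability theorems below hold for one convention if and only if they hold for the other.
\end{remark}

\begin{theorem}[{\cite[Theorems 1.4.1 and 1.4.2]{LL}}]\label{thm:LL}
For every finite rack $c$ and $i\geq0$ there is an integer $M$ with the following properties.
\begin{enumerate}
\item If $n_\lambda>M$ and $x\in c_\lambda$, then $[x]$ is an isomorphism on $H_i(\CHur^c_\bn;\ZZ)$.
\item If $n_\lambda>M$ for all $\lambda$, then each component of $\CHur^c_\bn$ maps to $\Conf_\bn$ by an isomorphism on $H_i(-;\ZZ[1/|G^0_c|])$.
\end{enumerate}
\end{theorem}

\subsection{The free algebra and its comodules}

Let $\Gamma$ be the monoid generated by $c$ subject to the relations $xy=(\cj xy)x$. Write $|\gamma|$ for the length of $\gamma\in\Gamma$. The maps $y\mapsto\cj xy$ extend to an action of $\Gamma$ on $c$, and so on $\Gamma$, and we have $\gamma\beta=(\cj\gamma\beta)\gamma$.

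Let $T$ be the free associative $k$-algebra on $c$. It is graded by $\Gamma$. We write $\bar v\in\Gamma$ for the degree of a homogeneous element $v$, and $|v|$ for the length of $\bar v$. Let $g_\gamma$ be the algebra automorphism of $T$ given by $g_\gamma(y)=(-1)^{|\gamma|}\,\cj\gamma y$ for $y\in c$. Give $T\otimes T$ the product
\[
(u\otimes v)(u'\otimes v')=u\,g_{\bar v}(u')\otimes vv',
\]
and let $\Delta\colon T\to T\otimes T$ be the algebra map with $\Delta(x)=x\otimes1+1\otimes x$ for $x\in c$. For instance,
\[
\Delta(xy)=xy\otimes1+x\otimes y-\cj xy\otimes x+1\otimes xy.
\]
The map $\Delta$ is coassociative, preserves $\Gamma$-degrees, and satisfies $\Delta g_\gamma=(g_\gamma\otimes g_\gamma)\Delta$.

\begin{definition}
A \emph{comodule} is a $\Gamma$-graded $k$-module $L$, free of finite rank in each degree, with a coassociative and counital coaction $\delta\colon L\to T\otimes L$ that preserves degrees. If $\delta(l)=\sum l'\otimes l''$ in $L$ and $\delta(p)=\sum p'\otimes p''$ in $P$, with all terms homogeneous, the coaction on $L\otimes P$ is
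\[
\delta(l\otimes p)=\sum l'\,g_{\overline{l''}}(p')\otimes(l''\otimes p'').
\]
\end{definition}

This is the ordinary tensor product of comodules over the bialgebra $T\rtimes k[\Gamma]$ in which $\Gamma$ is grouplike and $x\in c$ has coproduct $x\otimes1+\bar x\otimes x$; compare \cite{Rad}. In particular, it is associative and exact. Multiplication $T\otimes T\to T$ is a map of comodules, because $\Delta$ is an algebra map.

\begin{notation}
We use three kinds of comodules constantly.
\begin{itemize}
\item For $\gamma\in\Gamma$, let $k_\gamma$ be $k$ in degree $\gamma$ with trivial coaction. The unit is $k=k_1$.
\item For $x\in c$, let $\Lambda_x\subset T$ be the span of $1$ and $x$. It is an extension of $k_x$ by $k$.
\item For any subset $U\subset c$, let $T_U\subset T$ be the subalgebra generated by $U$. It is a subcomodule, since $T\otimes T_U$ is a subalgebra of $T\otimes T$ containing $\Delta(U)$.
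\end{itemize}
The automorphism $g_\gamma$ induces isomorphisms of comodules
\begin{equation}\label{eq:twist}
k_\gamma\otimes\Lambda_x\cong\Lambda_{\cj\gamma x}\otimes k_\gamma,
\qquad
k_\gamma\otimes T_U\cong T_{\cj\gamma U}\otimes k_\gamma .
\end{equation}
A comodule is \emph{built from} a family of comodules if it has an exhaustive increasing filtration, starting from $0$, whose successive quotients are finite direct sums of members of the family. Filtering by length shows that every comodule is built from the $k_\gamma$, with finitely many pieces of each length.
\end{notation}

\subsection{The cobar complex}

Let $T_+\subset T$ be the span of the nonempty words. For a comodule $L$, put $\Omega(L)=\bigoplus_{r\geq0}T_+^{\otimes r}\otimes L$, with the differential
\[
[w_1|\cdots|w_r]\,l\longmapsto
\sum_{a=1}^r(-1)^a[w_1|\cdots|\bar\Delta w_a|\cdots|w_r]\,l
+(-1)^{r+1}\sum[w_1|\cdots|w_r|l']\,l''.
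\]
Here $\bar\Delta w=\Delta w-w\otimes1-1\otimes w$ and $\sum l'\otimes l''=\delta(l)-1\otimes l$. The element $[w_1|\cdots|w_r]\,l$ has degree $\bar w_1\cdots\bar w_r\bar l\in\Gamma$. If this degree has length $N$, we give the element \emph{homological degree} $N-r\geq0$. The differential preserves the $\Gamma$-degree and lowers the homological degree by one. The functor $\Omega$ is exact. By the standard contraction of the cobar resolution, the homology of $\Omega(T)$ is $k$, in length $0$ and homological degree $0$.

\begin{proposition}[{\cite{Sal,ETW}}]\label{prop:salvetti}
The length $N$ part of $\Omega(k)$ computes $H_*(\Hur^c_N;k)$. The summand spanned by the $[w_1|\cdots|w_r]$ for which the word $w_1\cdots w_r$ lies in a given $B_N$-orbit computes the homology of the corresponding component. Adjoining $[x]$ at the right or left end induces, up to a sign independent of $x$, the map that adds a point labeled $x$ on that side.
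\end{proposition}

Indeed, $\Omega(k)$ in length $N$ is the Salvetti complex of $B_N$, for the generators $\sigma_a^{-1}$, with coefficients in $k[c^N]$. Its cells are indexed by compositions of $N$, and its boundary maps are signed sums of shuffles lifted to braids. This complex is natural in the coefficients and in the two standard inclusions $B_N\subset B_{N+1}$.

Consider the subrack generated by the letters of the words $w_1,\dots,w_r$. The first part of the differential acts by braid moves and preserves this subrack, while the last part can only enlarge it. Filtering by its size gives a finite filtration of $\Omega(L)$ with associated graded $\bigoplus_{c'}\Omega^{c'}(L)$, where $\Omega^{c'}(L)$ is spanned by the elements for which this subrack is $c'$. Each $\Omega^{c'}$ is an exact functor, and $\Omega^c(L)$ is a subcomplex of $\Omega(L)$. The complex $\Omega^c(k)$ computes the homology of $\coprod_\bn\CHur^c_\bn$.

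\begin{notation}\label{not:H}
Fix a union $A\subset c$ of components. The \emph{weight} $\wt(\gamma)\leq|\gamma|$ is the number of letters of $\gamma$ that lie in $A$. We write $H_{j,n}(L)$ for the homology of $\Omega^c(L)$ in homological degree $j$ and weight $n$, and $\widehat H_{j,n}(L)$ for that of $\Omega(L)$. Both vanish for $j<0$. Tensoring on the right with $k_\gamma$ only changes the grading, so
\begin{equation}\label{eq:shift}
H_{j,n}(L\otimes k_\gamma)=H_{j-|\gamma|,\,n-\wt(\gamma)}(L).
\end{equation}
The same formula holds for $\widehat H$ and for the homology of each $\Omega^{c'}$.
\end{notation}

\section{Algebra preliminaries}\label{sec:algebra}

This section supplies the relations among stabilization maps and the two decompositions on which the proof of Theorem~\ref{thm:main} rests. We keep Notation~\ref{not:H}.

\subsection{Stabilization operators}

For $x\in A$, the sequence $0\to L\to L\otimes\Lambda_x\to L\otimes k_x\to0$ and \eqref{eq:shift} give a long exact sequence
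\begin{equation}\label{eq:les}
H_{j+1,n+1}(L\otimes\Lambda_x)\xrightarrow{\ \pi\ }H_{j,n}(L)\xrightarrow{\ \rho_x\ }H_{j,n+1}(L)\xrightarrow{\ \iota\ }H_{j,n+1}(L\otimes\Lambda_x).
\end{equation}
The connecting map $\rho_x$ is natural in $L$. For $L=k$ it sends $[w_1|\cdots|w_r]$ to $(-1)^{r+1}[w_1|\cdots|w_r|x]$, so on each $H_j(\CHur^c_\bn;k)$ it is $\pm[x]$.

\begin{lemma}\label{lem:rho}
Let $P$ be a comodule and let $x,y\in A$.
\begin{enumerate}
\item On $H_{*,*}(P)$ we have $\rho_y\rho_x=\rho_x\rho_{\cj xy}$.
\item Let $C\subset T$ be a subalgebra and a subcomodule, with $x\in C$. Then $P\otimes C$ is a retract of $P\otimes C\otimes\Lambda_x$, and $\rho_x=0$ on $H_{*,*}(P\otimes C)$.
\item Let $x'=x\triangleright x$. On $H_{*,*}(P\otimes\Lambda_x)$ we have $\pi\rho_{x'}=0$ and $\rho_x\rho_{x'}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The length filtration of $\Lambda_x\otimes\Lambda_y$ has quotients $k$, $k_x\oplus k_y$ and $k_{xy}$. Tensor on the left with $P$. As for any three-step filtration, the two connecting maps
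\[
H_{*,*}(P\otimes k_{xy})\to H_{*,*}(P\otimes k_x)\oplus H_{*,*}(P\otimes k_y)\to H_{*,*}(P)
\]
compose to zero. The terms of $\delta(x\otimes y)$ whose first factor has length one are $-\cj xy\otimes(x\otimes1)$ and $x\otimes(1\otimes y)$. So under \eqref{eq:shift} the first map has components $-\rho_{\cj xy}$ and $\rho_x$. The second has components $\rho_x$ and $\rho_y$.

(2) Multiplication $C\otimes\Lambda_x\to C$ is a retraction. Hence $\iota$ is injective in \eqref{eq:les} for $L=P\otimes C$.

(3) By \eqref{eq:twist}, the operator $\rho_{x'}$ on $H_{*,*}(P\otimes k_x)$ corresponds under \eqref{eq:shift} to the operator $\pm\rho_{\cj x{x'}}=\pm\rho_x$ on $H_{*,*}(P)$. Naturality gives $\pi\rho_{x'}=\pm\rho_x\pi=0$. Thus the image of $\rho_{x'}$ lies in the image of $\iota$. Finally, $\rho_x\iota=\iota\rho_x=0$.
\end{proof}

\subsection{Two decompositions}

\begin{lemma}\label{lem:filter}
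Let $U\subset c$, and let $C\subset T$ be a subcomodule that is a free left $T_U$-submodule with a homogeneous basis $W$. Then each $C^{(r)}=\bigoplus_{w\in W,\,|w|\leq r}T_Uw$ is a subcomodule, and
\[
C^{(r)}/C^{(r-1)}\cong\bigoplus_{w\in W,\,|w|=r}T_U\otimes k_{\bar w}.
\]
\end{lemma}

\begin{proof}
The part $C_{\leq r}$ of $C$ of length at most $r$ is a subcomodule, and $C^{(r)}$ is the image of the comodule map $T_U\otimes C_{\leq r}\to T$. Multiplication therefore induces a comodule map $T_U\otimes(C_{\leq r}/C_{\leq r-1})\to C^{(r)}/C^{(r-1)}$. The coaction on $C_{\leq r}/C_{\leq r-1}$ is trivial, so the elements of $W$ of length $r$ span a subcomodule $\bigoplus k_{\bar w}$ of it. The restriction of our map to $T_U\otimes\bigoplus k_{\bar w}$ is bijective.
\end{proof}

\begin{example}\label{ex:filter}
If $U\subset U'$, the lemma applies to $C=T_{U'}$. The basis $W$ consists of the empty word and the words in $U'$ whose first letter is not in $U$. If $U'=U\sqcup\{x\}$, then $W$ has $|U'|^{r-1}$ elements of each length $r\geq1$, and multiplication identifies $T_U\otimes\Lambda_x$ with $C^{(1)}$. We obtain an exact sequence
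\begin{equation}\label{eq:onelabel}
0\to T_U\otimes\Lambda_x\to T_{U\cup\{x\}}\to Q\to0,
\end{equation}
where $Q$ is built from comodules $T_U\otimes k_\gamma$ with $|\gamma|\geq2$.
\end{example}

The second decomposition is a braided form of Lazard elimination, and an instance of Radford's decomposition of a Hopf algebra with a projection \cite{Rad}. We give a proof, since we need it over $\ZZ$.

\begin{lemma}\label{lem:elim}
Let $E\subset D$ be subracks of $c$, and let $U=D\setminus E$. There is a subalgebra $C$ with $T_U\subset C\subset T_D$ that is a subcomodule and has the following properties.
\begin{enumerate}
\item Multiplication $C\otimes T_E\to T_D$ is an isomorphism of comodules.
\item The quotient $C/T_U$ is built from comodules $T_U\otimes k_\gamma$ with $|\gamma|\geq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $e\in E$, put $\ad_e(v)=ev-g_e(v)e$. If $v$ is homogeneous, this is homogeneous of degree $e\bar v$. Let $C$ be the subalgebra generated by the elements
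\begin{equation}\label{eq:gens}
\ad_{e_1}\cdots\ad_{e_r}(u),\qquad r\geq0,\quad e_1,\dots,e_r\in E,\quad u\in U.
\end{equation}
Each $e\in E$ permutes $E$ and $U$. We have $g_e\ad_f=-\ad_{\cj ef}g_e$ for $f\in E$, and $\ad_e(vw)=\ad_e(v)w+g_e(v)\ad_e(w)$. So $C$ is stable under $g_e$ and $\ad_e$. If $\Delta v=\sum v'\otimes v''$, then
\[
\Delta(\ad_ev)=\sum\Bigl(ev'\otimes v''-g_e(v')g_\beta(e)\otimes g_e(v'')+g_e(v')\otimes\ad_e(v'')\Bigr),
\]
where $\beta$ is the degree of $g_e(v'')$. By induction on $r$, the coproduct of each generator lies in the subalgebra $T\otimes C$. Hence $C$ is a subcomodule.

Every word in $D$ is uniquely a product of blocks $e_1\cdots e_ru$ followed by a word in $E$. Replace each block by the corresponding element \eqref{eq:gens}. The result is the original word, plus a combination of words of the same length in which the sum of the positions of the letters from $U$ is strictly smaller. These elements therefore form a basis of $T_D$. This proves (1), and shows that $C$ is the free algebra on the elements \eqref{eq:gens}. In particular, $C$ is a free left $T_U$-module with basis consisting of $1$ and the monomials whose first factor has $r\geq1$. Now (2) follows from Lemma~\ref{lem:filter}.
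\end{proof}

\section{The stability range for connected Hurwitz spaces}\label{sec:stability}

We now prove Theorem~\ref{thm:main}. We begin with a vanishing line for $T_A$ in \S\ref{sec:base}, show how to delete a letter in \S\ref{sec:delete}, and run the induction in \S\ref{sec:induction}.

\subsection{The full set of letters}\label{sec:base}

For transpositions, a geometric version of the next estimate is proved with arc complexes in \cite[\S3]{Wen}.

\begin{proposition}\label{prop:base}
We have $H_{j,n}(T_A)=0$ for $n>j+\ell(A)$.
\end{proposition}

\begin{proof}
We first show that $\widehat H_{j,n}(T_A)=0$ for $n>j$, by induction on the length grading. In this range $\widehat H_{j,n}(T)=0$, so $\widehat H_{j,n}(T_A)$ is a quotient of $\widehat H_{j+1,n}(T/T_A)$. By Example~\ref{ex:filter}, $T/T_A$ is built from comodules $T_A\otimes k_\gamma$ with $\wt(\gamma)\leq|\gamma|-1$. Each contributes $\widehat H_{j+1-|\gamma|,\,n-\wt(\gamma)}(T_A)$ in a smaller length. This vanishes by induction, since $n-\wt(\gamma)>j+1-|\gamma|$.

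We now prove the proposition for all pairs $(c,A)$ by induction on $|c|$, the empty rack being trivial. The complex $\Omega(T_A)$ has a basis of elements $[w_1|\cdots|w_r]\,l$ in which $w_1,\dots,w_r,l$ are words. The differential preserves the subrack generated by the letters of all of these words, including $l$. Let $X$ be the direct summand on which this subrack is $c$. It contains $\Omega^c(T_A)$, and its homology vanishes for $n>j$ by the first paragraph.

The quotient $X/\Omega^c(T_A)$ has a finite filtration whose pieces are direct summands of the complexes $\Omega^{c'}(T_A)$, where $c'\subsetneq c$ is a subrack such that $c'\cup A$ generates $c$. Put $A'=A\cap c'$. This is a union of components of $c'$. It is a proper subrack of $A$, so $\ell(A')\leq\ell(A)-1$. By induction, the homology of $\Omega^{c'}(T_{A'})$ vanishes for $n>j+\ell(A)-1$. By Example~\ref{ex:filter} and \eqref{eq:shift}, the same holds for $\Omega^{c'}(T_A)$, and hence for $X/\Omega^c(T_A)$. The long exact sequence of $\Omega^c(T_A)\subset X$ finishes the proof.
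\end{proof}

\subsection{Deleting a letter}\label{sec:delete}

\begin{definition}
Let $b$ be an integer. A comodule $L$ is \emph{$b$-bounded} if $H_{j,n}(L)=0$ whenever $n>3j+b$. It is \emph{eventually acyclic} if, for each $j$, we have $H_{j,n}(L)=0$ for all large $n$. It is \emph{eventually stable} if $L\otimes\Lambda_x$ is eventually acyclic for every $x\in A$.
\end{definition}

By Theorem~\ref{thm:LL}(1), \eqref{eq:les} and universal coefficients, the comodule $k$ is eventually stable when $A$ is a single component.

\begin{lemma}\label{lem:tensor}
If $P$ is $b$-bounded, eventually acyclic, or eventually stable, then $P\otimes L$ has the same property for every comodule $L$.
\end{lemma}

\begin{proof}
Build $L$ from the $k_\gamma$ and use \eqref{eq:shift}. Only the finitely many pieces with $|\gamma|\leq j$ contribute in homological degree $j$. For the third property, use also $P\otimes k_\gamma\otimes\Lambda_x\cong P\otimes\Lambda_{\cj\gamma x}\otimes k_\gamma$.
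\end{proof}

In the rest of this section we use \eqref{eq:onelabel} and Lemma~\ref{lem:elim} only for subsets of $A$, so the elements $\gamma$ that occur in them satisfy $\wt(\gamma)=|\gamma|$.

\begin{lemma}\label{lem:error}
Fix integers $j$ and $B$, a subset $U\subset A$, and a comodule $P$. Suppose that $H_{i,n}(P\otimes T_U)=0$ whenever $i<j$ and $n>3i+B$. Let $Q$ be built from comodules $T_U\otimes k_\gamma$ with $\wt(\gamma)=|\gamma|\geq2$. Then $H_{j+1,n}(P\otimes Q)=0$ for $n\geq3j+B$.
\end{lemma}

\begin{proof}
A piece with $|\gamma|=r$ contributes $H_{j+1-r,\,n-r}(P\otimes T_U)$. Since $r\geq2$, we have $j+1-r<j$ and $(n-r)-3(j+1-r)\geq B+2r-3>B$.
\end{proof}

The next lemma is the step that produces the coefficient $3$.

\begin{lemma}\label{lem:key}
Let $U\subset A$, and let $x,y\in A\setminus U$, possibly equal. Suppose that $P\otimes T_{U\cup\{x\}}$ and $P\otimes T_{U\cup\{y\}}$ are $b$-bounded, and that $\rho_y\rho_x=0$ on $H_{*,*}(P\otimes T_U)$. Then $P\otimes T_U$ is $(b+1)$-bounded, and the maps
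\[
\rho_x,\rho_y\colon H_{j,n-1}(P\otimes T_U)\to H_{j,n}(P\otimes T_U)
\]
are surjective for $n>3j+b$.
\end{lemma}

\begin{proof}
We prove both assertions by induction on $j$; there is nothing to prove for $j<0$. From \eqref{eq:onelabel} we get an exact sequence
\[
H_{j+1,n}(P\otimes Q)\to H_{j,n}(P\otimes T_U\otimes\Lambda_x)\to H_{j,n}(P\otimes T_{U\cup\{x\}}).
\]
Let $n>3j+b$. The right term vanishes by hypothesis. The left term vanishes by induction and Lemma~\ref{lem:error} with $B=b+1$. By \eqref{eq:les}, $\rho_x$ surjects onto $H_{j,n}(P\otimes T_U)$. The same argument applies to $\rho_y$. If $n>3j+b+1$, it follows that
\[
\rho_y\rho_x\colon H_{j,n-2}(P\otimes T_U)\to H_{j,n}(P\otimes T_U)
\]
is surjective. This map is zero, so its target vanishes.
\end{proof}

\subsection{The induction}\label{sec:induction}

For a subset $E\subset A$, put $\kappa(E)=|E|+\ell(E)$.

\begin{proposition}\label{prop:main}
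Let $D\subset A$ be a nonempty subrack. Let $P$ be an eventually stable comodule such that $P\otimes T_D$ is $b$-bounded. For every $x\in D$, the map $\rho_x\colon H_{j,n}(P)\to H_{j,n+1}(P)$ is an isomorphism whenever $n>3j+b+\kappa(D)$.
\end{proposition}

\begin{proof}
We use induction on $|D|$, for all $P$ and $b$ simultaneously. The main step is the following claim.
\begin{itemize}
\item[$(\star)$] If $E\subsetneq D$ is any proper subset and $U=D\setminus E$, then $P\otimes T_U$ is $(b+\kappa(E))$-bounded.
\end{itemize}
We prove $(\star)$ by a second induction, on $|E|$. For $E=\emptyset$ it is our hypothesis.

\emph{Case 1: $E$ is not a subrack.} Choose $x,y\in E$ with $\cj xy\notin E$. Since $D$ is a subrack, $\cj xy\in U$. By Lemma~\ref{lem:rho}(1) and (2), we have $\rho_y\rho_x=\rho_x\rho_{\cj xy}=0$ on $H_{*,*}(P\otimes T_U)$. Removing an element from $E$ lowers $\kappa(E)$ by at least one, so $P\otimes T_{U\cup\{x\}}$ and $P\otimes T_{U\cup\{y\}}$ are $(b+\kappa(E)-1)$-bounded. Lemma~\ref{lem:key} gives $(\star)$.

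\emph{Case 2: $E$ is a nonempty subrack.} Take $C$ as in Lemma~\ref{lem:elim}. The comodule $P\otimes C$ is eventually stable by Lemma~\ref{lem:tensor}, and $(P\otimes C)\otimes T_E\cong P\otimes T_D$ is $b$-bounded. As $|E|<|D|$, the proposition applies to $E$ and $P\otimes C$. Thus, for $e\in E$,
\[
\rho_e\colon H_{j,n}(P\otimes C)\to H_{j,n+1}(P\otimes C)
\]
is an isomorphism for $n>3j+b+\kappa(E)$. Now choose $u\in U$. By Lemma~\ref{lem:rho}(2), $P\otimes C$ is a retract of $P\otimes C\otimes\Lambda_u$, so it is eventually acyclic. Iterating $\rho_e$, we conclude that $P\otimes C$ is $(b+\kappa(E))$-bounded. Finally, consider the exact sequence
\[
H_{j+1,n}(P\otimes(C/T_U))\to H_{j,n}(P\otimes T_U)\to H_{j,n}(P\otimes C).
\]
By Lemma~\ref{lem:elim}(2) and Lemma~\ref{lem:error} with $B=b+\kappa(E)$, induction on $j$ shows that the middle term vanishes for $n>3j+b+\kappa(E)$. This completes the proof of $(\star)$.

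It remains to delete the last letter. Put $b'=b+\kappa(D)-2$. For $y\in D$ we have $\ell(D\setminus\{y\})\leq\ell(D)-1$, because a chain of subracks in $D\setminus\{y\}$ can be extended by $D$. So $(\star)$ shows that $P\otimes T_{\{y\}}$ is $b'$-bounded for every $y\in D$. By \eqref{eq:twist} there is an exact sequence
\[
0\to P\otimes T_{\{y\}}\to P\otimes\Lambda_x\otimes T_{\{y\}}\to P\otimes T_{\{\cj xy\}}\otimes k_x\to0,
\]
so $P\otimes\Lambda_x\otimes T_{\{y\}}$ is $b'$-bounded for every $y\in D$ as well.

Let $x'=x\triangleright x\in D$. By Lemma~\ref{lem:rho}(3), we may apply Lemma~\ref{lem:key} to the comodule $P\otimes\Lambda_x$, the set $U=\emptyset$, and the pair $(x',x)$. It shows first that $P\otimes\Lambda_x$ is $(b'+1)$-bounded. By \eqref{eq:les}, the map $\rho_x\colon H_{j,n}(P)\to H_{j,n+1}(P)$ is then surjective for $n>3j+b'$. It shows second that $\rho_{x'}$ surjects onto $H_{j+1,n+1}(P\otimes\Lambda_x)$ for $n>3j+b'+2$. Since $\pi\rho_{x'}=0$, the map $\pi$ in \eqref{eq:les} vanishes in that range, so $\rho_x$ is injective there. As $b'+2=b+\kappa(D)$, we are done.
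\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:value}}\label{proof:main}
Take $k=\ZZ$, $A=D=c_\lambda$ and $P=k$. Then $P$ is eventually stable, and $P\otimes T_D=T_A$ is $\ell(c_\lambda)$-bounded by Proposition~\ref{prop:base}. By Proposition~\ref{prop:main}, $\rho_x$ is an isomorphism on $H_{i,n}(k)$ for $n>3i+|c_\lambda|+2\ell(c_\lambda)$. This map is the direct sum of the maps $\pm[x]$ on $H_i(\CHur^c_\bn;\ZZ)$ over all $\bn$ with $n_\lambda=n$, which proves the theorem.

In the range of the corollary, every stabilization map is an isomorphism on $H_0$ and on $H_i$. It is therefore a bijection on components and an isomorphism on $H_i$ of each component. The theorem for the trivial rack on $\upsilon$ elements gives the same for $\Conf_\bn$, since $n_\lambda>3i+3$. Stabilization commutes with the projection to configuration space, so we may stabilize until Theorem~\ref{thm:LL}(2) applies. \qed

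\section{Sharpness of the slope}\label{sec:sharp}

In this section $c_0=\{x,y,z\}$ is the rack of transpositions in $S_3$. We form $T$ and $\Omega$ for this rack, with $k=\QQ$ and $A=c_0$, so that weight equals length. The operators below satisfy the relations of the Fomin--Kirillov algebra \cite{FK}, and we use its nil-Coxeter subalgebra; see \cite{BLM} for related freeness statements. The periodicity we find is a relative of the polynomial generator in the cohomology of the Fomin--Kirillov algebra computed by \c{S}tefan and Vay \cite{SV}. We do not use their result.

\subsection{A periodic comodule}

\begin{lemma}\label{lem:periodic}
There is a comodule $L$ such that, for every $j\geq0$, we have $\widehat H_{j,3j}(L)\cong\QQ$ and $\widehat H_{j,n}(L)=0$ for $n<3j$.
\end{lemma}

\begin{proof}
For $a\in c_0$, define $\partial_a\colon T\to T$ by requiring that the component of $\Delta v$ in $T\otimes\QQ a$ be $\partial_a(v)\otimes a$. By coassociativity, $\partial_a$ is a comodule map $T\to T\otimes k_a$. It satisfies
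\[
\partial_a(vw)=v\,\partial_a(w)+\partial_a(v)\,g_a(w),
\qquad
g_a\partial_b=-\partial_{\cj ab}\,g_a.
\]
We claim that $\partial_a^2=0$ and $\partial_x\partial_y+\partial_y\partial_z+\partial_z\partial_x=0$. These operators kill words of length at most one. So by induction on length it suffices to check that, on a product $vw$, the terms in which each factor is differentiated once cancel. For $\partial_a^2$ these terms are $\partial_a(v)(g_a\partial_a+\partial_ag_a)(w)=0$. For $\partial_x\partial_y$ they are $\partial_x(v)\,g_x\partial_y(w)-\partial_y(v)\,g_y\partial_z(w)$, whose sum over the cyclic permutations of $x,y,z$ is zero. Since also $g_xg_y=g_yg_z=g_zg_x$, the claim follows. It implies
\[
\partial_x\partial_y\partial_x=-\partial_y\partial_z\partial_x=\partial_y\partial_x\partial_y.
\]
Thus $\partial_x$ and $\partial_y$ make $T$ a module over
\[
R=\QQ\langle X,Y\rangle/(X^2,\ Y^2,\ XYX-YXY).
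\]
This is a local Frobenius algebra with basis $1,X,Y,XY,YX,XYX$, whose socle is spanned by $XYX$.

Put $K_a=\ker\partial_a$ and $L=K_x\cap K_y$. These are subcomodules of $T$, and $L$ is the socle of the $R$-module $T$. Let $\omega=xyx\in T$. Then $\partial_x\omega=zx+xy$, so $\partial_x\partial_y\partial_x\omega=1$. The map $L\otimes R\to T$ sending $l\otimes r$ to $l\cdot r(\omega)$ is $R$-linear by the Leibniz rule, and is bijective on socles. It is therefore injective. It splits because $R$ is self-injective, and a complement has zero socle and so is zero. Hence $T$ is a free $R$-module.

It follows that the sequences of comodules
\begin{gather*}
0\to K_a\to T\xrightarrow{\ \partial_a\ }K_a\otimes k_a\to0\qquad(a=x,y),\\
0\to L\to K_x\oplus K_y\to T\xrightarrow{\ \partial_x\partial_y\partial_x\ }L\otimes k_{xyx}\to0
\end{gather*}
are exact, as one sees by checking the corresponding sequences for the module $R$. Recall that $\widehat H_{j,n}(T)=0$ unless $j=n=0$. The first sequence gives $\widehat H_{j,n}(K_a)\cong\widehat H_{j,n-1}(K_a)$ for $j\geq1$. These groups vanish in negative weight, so they vanish for all $n$ when $j\geq1$. The second sequence then gives, for $j\geq1$,
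\[
\widehat H_{j,n}(L)\cong\widehat H_{j+1,n}(K_x+K_y)\cong\widehat H_{j+2,n}(L\otimes k_{xyx})=\widehat H_{j-1,n-3}(L).
\]
So $\widehat H_{j,n}(L)\cong\widehat H_{0,n-3j}(L)$. This is zero for $n<3j$, and is $\QQ$ for $n=3j$.
\end{proof}

\subsection{Unstable classes}

\subsubsection{Proof of Theorem~\ref{thm:sharp}}\label{proof:sharp}
Suppose that such $I$ and $J$ exist for $c$. We may assume $I\geq1$, and we enlarge $J$ freely. For $n\geq2$, the space $\Conf_n$ has the rational homology of a circle, and adding a point is a rational homology equivalence. So Theorem~\ref{thm:LL}(2) gives $H_i(\CHur^c_n;\QQ)=0$ for $i\geq2$ and $n>Ii+J$.

The finite covering $\CHur^c_n\to\CHur^{c_0}_n$ is surjective for large $n$. Indeed, by stability of $H_0$, every component of the target contains a tuple that ends with the images of all the elements of $c$, and such a tuple lifts to one that generates $c$. By transfer, $H_i(\CHur^{c_0}_n;\QQ)=0$ for $i\geq2$ and $n>Ii+J$. The rest of $\Hur^{c_0}_n$ consists of three copies of $\Conf_n$, so the same vanishing holds for $\Hur^{c_0}_n$.

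For any comodule $P$, let $\mu$ be the endomorphism of $\Omega(P)$ given by concatenation on the left with $[x|x]+[y|y]+[z|z]$. It is a chain map of weight $2$, natural in $P$. By the classical theorem of Clebsch and Hurwitz, for large $n$ the space $\CHur^{c_0}_n$ has three components, distinguished by the product of the tuple in $S_3$. By Theorem~\ref{thm:LL}(2), for $i=0,1$ and large $n$, the group $\widehat H_{i,n}(k)$ has a basis indexed by the six components of $\Hur^{c_0}_n$, obtained from a generator of $H_i(\Conf_n;\QQ)$. In these bases $\pm\mu$ is triangular with diagonal entries $3,3,3,1,1,1$, so it is invertible. Together with the previous paragraph, this shows that the cone of $\mu$ on $\Omega(k)$ has no homology in bidegree $(j,n)$ for $n>Ij+J$.

Let $L$ be as in Lemma~\ref{lem:periodic}. Since $L$ is built from the $k_\gamma$ and $I\geq1$, the cone of $\mu$ on $\Omega(L)$ also has no homology for $n>Ij+J$. As $I<3$, the map $\mu\colon\widehat H_{j,3j-2}(L)\to\widehat H_{j,3j}(L)$ is then surjective for large $j$. But its source is zero and its target is not. \qed

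\section{Betti numbers}\label{sec:betti}

In this section $k$ is a field and $m=|c|\geq1$. We first bound the Betti numbers for a fixed number of branch points, and then use stability to remove the dependence on that number.

\subsection{A fixed number of branch points}

\begin{proposition}\label{prop:betti}
For all $N,i\geq0$,
\[
\dim H_i(\Hur^c_N;k)\leq(N+1)^{m-1}\binom Nim^i\leq(N+1)^{m-1}(3/2)^N(2m)^i.
\]
\end{proposition}

\begin{proof}
Take $A=c$, and for $U\subset c$ put $p_U=\sum_{j,N}\dim\widehat H_{j,N}(T_U)\,s^jt^N$. Then $p_c=1$, and $p_\emptyset$ is the series we wish to bound. For $x\notin U$, consider the exact sequence
\[
\widehat H_{j+1,N}(T_{U\cup\{x\}}/T_U)\to\widehat H_{j,N}(T_U)\to\widehat H_{j,N}(T_{U\cup\{x\}}).
\]
By Example~\ref{ex:filter} and \eqref{eq:shift}, it gives the coefficientwise inequality
\[
p_U\leq p_{U\cup\{x\}}+f\,p_U,\qquad\text{where}\quad f=\sum_{r\geq1}m^{r-1}s^{r-1}t^r.
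\]
The series $f$ has nonnegative coefficients and is divisible by $t$, so iterating yields $p_U\leq(1-f)^{-1}p_{U\cup\{x\}}$. Hence
\[
p_\emptyset\leq(1-f)^{-m}=\sum_{a\geq0}\binom{a+m-1}{m-1}f^a.
\]
Only $a=N-i$ contributes to the coefficient of $s^it^N$. The coefficient of $s^it^N$ in $f^{N-i}$ is $m^i$ times the number of compositions of $N$ into $N-i$ parts, and that number is at most $\binom Ni$. Since $\binom{a+m-1}{m-1}\leq(a+1)^{m-1}$, the first inequality follows. The second holds because $\binom Ni2^{-i}\leq(1+\frac12)^N$.
\end{proof}

\subsection{A uniform bound}

\subsubsection{Proof of Theorem~\ref{thm:betti}}\label{proof:betti}
Choose $x_\lambda\in c_\lambda$ for each $\lambda$, and put $P=\Lambda_{x_1}\otimes\dots\otimes\Lambda_{x_\upsilon}$. First take $A=c_\lambda$. Since $k$ is eventually stable, Lemma~\ref{lem:tensor} shows that $\Lambda_{x_1}\otimes\dots\otimes\Lambda_{x_{\lambda-1}}$ is eventually stable, and then that $P$ is eventually acyclic. This holds for every $\lambda$, so $P$ is also eventually acyclic for $A=c$, which we take from now on. In particular, $P$ is eventually stable.

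The comodule $P\otimes T$ is built from the $k_\gamma\otimes T\cong T\otimes k_\gamma$, so it is $\ell(c)$-bounded by Proposition~\ref{prop:base}. Proposition~\ref{prop:main} with $D=c$, combined with eventual acyclicity, shows that $P$ is $3m$-bounded. Moreover, $P$ is built from $2^\upsilon\leq2^m$ comodules $k_\gamma$. The last bound in Proposition~\ref{prop:betti} is increasing in $N$ and $i$, so
\[
\sum_N\dim H_{i,N}(P)\leq2^m(3i+3m+1)^m(3/2)^{3i+3m}(2m)^i\leq\bigl(27m(i+1)\bigr)^m(27m/4)^i,
\]
where we used $3i+3m+1\leq4m(i+1)$.

Finally, let $h_L(\bn)$ be the dimension of the $i$th homology of the summand of $\Omega^c(L)$ with $n_\lambda$ letters in $c_\lambda$ for each $\lambda$. The sequence \eqref{eq:les} gives $h_L(\bn)\leq h_L(\bn-\mathbf e_\lambda)+h_{L\otimes\Lambda_{x_\lambda}}(\bn)$, and therefore
\[
h_L(\bn)\leq\sum_{a\geq0}h_{L\otimes\Lambda_{x_\lambda}}(\bn-a\mathbf e_\lambda).
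\]
Applying this for $\lambda=1,\dots,\upsilon$ in turn gives $\dim H_i(\CHur^c_\bn;k)=h_k(\bn)\leq\sum_{\bn'}h_P(\bn')$. This is the sum that we have just bounded. \qed

\section{Applications over finite fields}\label{sec:arith}

We deduce the two applications from the trace formula, by the method of \cite{EVW}.

\subsection{Counting covers}

\subsubsection{Proof of Theorem~\ref{thm:points}}\label{proof:points}
Put $m=|c|$. We have $\theta<1$ because $(27/4)^2<46$. Coloring the branch points by inertia class gives a finite \'etale surjection $Z_{\overline\FF_q}\to\Conf_{\bn,\overline\FF_q}$. Frobenius permutes the inertia classes through the powering action of $q$. Twisting $\Conf_\bn$ by this permutation of the colors gives the form $Y$, and our map descends to a map $Z\to Y$ over $\FF_q$. Both varieties are smooth of dimension $n$.

Choose an auxiliary prime $p$ larger than $n$, $q$ and $|G|$. The $\QQ_p$-cohomology of Hurwitz and configuration spaces over $\overline\FF_q$ agrees, component by component, with that over $\mathbb C$; see \cite[Proposition 7.7]{EVW} and \cite[Remark 8.4.3]{LL}. If $Z$ is a component of the quotient by $G$, then it is geometrically a finite quotient of a component of $\CHur^{G,c}_n$, so its Betti numbers are at most those of that component.

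Put $i_0=\nu/3-m$. The Frobenius equivariant map $H^i(Y_{\overline\FF_q};\QQ_p)\to H^i(Z_{\overline\FF_q};\QQ_p)$ is injective by transfer. By Corollary~\ref{cor:value} and a comparison of dimensions, it is an isomorphism for $i<i_0$. For every $i$, both groups satisfy the bound of Theorem~\ref{thm:betti}; for $Y$, apply that theorem to the trivial rack on $\upsilon\leq m$ elements. By the Grothendieck--Lefschetz trace formula, Poincar\'e duality and Deligne's bound, the group $H^i$ contributes at most $q^{n-i/2}\dim H^i$ in absolute value to the number of points. Hence
\[
\bigl|\,|Z(\FF_q)|-|Y(\FF_q)|\,\bigr|
\leq2q^n\sum_{i\geq\max(0,i_0)}\bigl(27m(i+1)\bigr)^m\theta^i
=O_{m,q}\bigl(\nu^m\theta^{\nu/3}q^n\bigr).
\]
If $\upsilon=1$, then $\nu=n$ and $Y=\Conf_n$, which has $q^n-q^{n-1}$ points for $n\geq2$. \qed

\subsection{Cohen--Lenstra moments}

\subsubsection{Proof of Theorem~\ref{thm:cl}}\label{proof:cl}
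We may assume $H\neq0$. Let $G=H\rtimes\ZZ/2\ZZ$, with $\ZZ/2\ZZ$ acting by inversion. The involutions form a generating conjugacy class $c$ with $|c|=|H|$. Put $X_n=\CHur^{G,c}_{n,\FF_q}/G$. We use two known facts, valid for $n$ odd and any $q$ coprime to $2|H|$.
\begin{enumerate}
\item By class field theory, $\sum_{K\in\mathfrak S_n}|\Surj(\Cl(\mathcal O_K),H)|=2|X_n(\FF_q)|$.
\item For large $n$, exactly $|(\wedge^2H)[q-1]|$ components of $X_n$ are geometrically irreducible.
\end{enumerate}
The first is \cite[Proposition 8.7]{EVW}, whose proof uses only that $|H|$ is odd and prime to $q$. The second is the count of Frobenius-fixed lifting invariants \cite{Wood} that gives the main term in \cite[\S5]{LLcl}: for large $n$ the geometric components are indexed by $\wedge^2H$, and Frobenius acts by multiplication by $q^{\pm1}$.

Since $X_n$ is smooth, its other components have no rational points. We have $|\mathfrak S_n|=2(q^n-q^{n-1})$, so the result follows by applying Theorem~\ref{thm:points} to each component in (2). \qed

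\section{Further questions}\label{sec:questions}

\subsection{The intercept}
Unlike the slope, the intercept in Theorem~\ref{thm:main} has to depend on the rack. For the transpositions in $S_d$, the space $\CHur^c_n$ is empty for $n=d-2$ and nonempty for $n=d-1$. So the best intercept valid for all racks of size at most $m$ grows at least like $\sqrt m$, and we have shown that it is at most $3m$. We have not been able to close this gap.

\begin{question}
Does Theorem~\ref{thm:main} hold for $n_\lambda>3i+O(\sqrt{|c_\lambda|})$? For the transpositions in $S_d$, does it hold for $n>3i+2d+O(1)$?
\end{question}

The second range would depend only on the genus of the cover, as the ranges of \cite{Wen} do in low degrees.

\subsection{The slope of an individual rack}
Theorem~\ref{thm:sharp} gives infinitely many racks whose optimal coefficient is exactly $3$, while the computations in \cite{Ma} give racks for which it is rationally smaller.

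\begin{question}
Which racks have optimal coefficient $3$? Do the transpositions in $S_d$ have this property for every $d\geq3$?
\end{question}

\end{document}
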